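\documentclass[reqno]{amsart}

\usepackage{a4,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\tr}{tr}

\title[Uniform Distribution of Word Spheres]{Uniform Distribution of Word Spheres in Euclidean and Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question of Arnold and Krylov on the uniform distribution of word spheres in Euclidean and
hyperbolic space, for all non-elementary hyperbolic groups and all finite symmetric generating sets.
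Dense orbits in Euclidean space are always uniformly distributed, and orbits in hyperbolic space never are.
We also treat free metabelian groups acting on the plane. As a corollary, we settle the question for generic
isometries when each point of the orbit is counted only once.
\end{abstract}

\maketitle

\section{Introduction and Results}
Let $G$ be a group with a finite symmetric generating set $S$, and let $W_n$ and $B_n$ be the sphere and the ball of
radius $n$ about the identity in the word metric. Suppose that $G$ acts by isometries, not necessarily faithfully, on a
complete connected Riemannian manifold $X$ of positive dimension, and fix $x \in X$. We say that the spheres are
\emph{uniformly distributed} if
\begin{equation} \label{ud}
\lim_{n\to\infty} \frac{\sum_{g \in W_n} f_1(gx)}{\sum_{g \in W_n} f_2(gx)} = \frac{\int_X f_1}{\int_X f_2}
\end{equation}
for all non-negative, non-zero $f_1,f_2 \in C_c(X)$. The same definition applies to balls. Either property forces the
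orbit $Gx$ to be dense, and summing over $n$ shows that uniform distribution of spheres implies that of balls.
In 1963, Arnold and Krylov \cite{ak} proved (\ref{ud}) for a free group acting on the two-dimensional sphere by
rotations with a dense orbit. They asked whether the same holds for isometries of Euclidean or hyperbolic space.

Most work on the Euclidean question replaces the uniform measure on $W_n$ by the law of a random walk. In that form
it was solved for the plane by Kazhdan \cite{kaz} and Guivarc'h \cite{gui}, and in all dimensions by Varj\'u \cite{varju},
who proved a local limit theorem. Vorobets \cite{vor} treated word averages in the plane for free groups, free semigroups and
free products of groups of order two. For a general hyperbolic group, local limit theorems have been obtained for actions
by translations: see Cantrell \cite{stats} for homomorphisms to $\R$, and Cantrell and Sharp \cite{cs} for homomorphisms to
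$\Z^d$. Gekhtman, Taylor and Tiozzo \cite{gtt} studied actions of hyperbolic groups on homogeneous spaces of finite
volume. Breuillard \cite{bre} proved that word balls of dense subgroups are uniformly distributed in simply connected
nilpotent Lie groups, and recorded the semisimple case as open even for $\mathrm{SL}_2(\R)$. In this paper we decide whether
(\ref{ud}) holds, in both geometries and in every dimension, for all non-elementary hyperbolic groups.

\begin{theorem} \label{euclid}
Let $G$ be a non-elementary hyperbolic group with any finite symmetric generating set. Suppose that $G$ acts on $\R^d$,
$d \ge 1$, by isometries with a dense orbit. Then there exists $c_0>0$ such that, for all $x \in \R^d$ and $f \in C_c(\R^d)$,
\[
\lim_{n\to\infty} \frac{n^{d/2}}{\#W_n} \sum_{g \in W_n} f(gx) = c_0 \int_{\R^d} f .
\]
In particular, the spheres are uniformly distributed.
\end{theorem}

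The limit holds along all radii, and no spectral gap or Diophantine condition is assumed. In hyperbolic space the answer is
the opposite one.

\begin{theorem} \label{lob}
Let $G$ be a non-elementary hyperbolic group with any finite symmetric generating set, acting on $X$ as above. If the balls are
uniformly distributed, then the closure of the image of $G$ in $\mathrm{Isom}(X)$ is amenable and unimodular.
If $X=\HH^d$, $d \ge 2$, then neither the balls nor the spheres are uniformly distributed.
\end{theorem}

Generic rotations of the sphere generate a free group, so the theorem of Arnold and Krylov generically counts each point of
the orbit once. This is not so in the plane. There the orientation preserving isometries form a metabelian group, and sums
over a free group count points with very uneven multiplicities. To remove these we need the following result.

\begin{theorem} \label{meta}
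Let $G$ be the free metabelian group with basis $a_1,\ldots,a_k$, $k \ge 2$, and let $S=\{a_1^{\pm1},\ldots,a_k^{\pm1}\}$.
Suppose that $G$ acts on $\R^2$ through a dense subgroup of the orientation preserving isometries. Then, for every $x \in \R^2$,
the spheres are uniformly distributed.
\end{theorem}

Together, the three theorems give the following corollary.

\begin{corollary} \label{generic}
Let $X$ be $\R^d$ or $\HH^d$, with $d \ge 2$, and fix $x \in X$ and $k \ge 2$. Given $k$ orientation preserving isometries of $X$,
let $O_n$ be the set of points which can be reached from $x$ by $n$, and no fewer, applications of these isometries and their
inverses. For Haar almost every $k$-tuple for which the orbit of $x$ is dense, the sets $O_n$ are uniformly distributed if $X=\R^d$
and are not uniformly distributed if $X=\HH^d$.
\end{corollary}

\begin{proof}
Let $w$ be a word in $k$ letters. If $w$ fixes $x$ for every $k$-tuple then, by conjugation, it fixes every point, so it is a law
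of the connected Lie group $\mathrm{Isom}^+(X)$. Otherwise the tuples for which $w$ fixes $x$ form a proper analytic subset, which
is null. So, almost surely, $g \mapsto gx$ is a bijection from $W_n$ to $O_n$, where $G$ is the free group of rank $k$ modulo the laws
of $\mathrm{Isom}^+(X)$. If $X \ne \R^2$ then $\mathrm{Isom}^+(X)$ contains non-abelian free groups, so $G$ is free and
Theorem \ref{euclid} or \ref{lob} applies. If $X=\R^2$ then $G$ is free metabelian, by formula (\ref{flow}) below. Almost surely the first
two isometries are rotations of infinite order with different centres. They then generate a dense subgroup, and Theorem \ref{meta} applies.
\end{proof}

\begin{remark}
Theorem \ref{lob} does not say whether the ratios in (\ref{ud}) converge to those of some other measure on $\HH^d$, as they do for
the random walks with a density considered by Bougerol \cite{boug}. We do not address that question.
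\end{remark}

We study $W_n$ through the Markov chains carried by a geodesic automaton, as in \cite{cf}, \cite{stats}, \cite{cs} and \cite{gtt}.
There are three difficulties.\\
(i) The automaton may have several maximal components, and the action has to be non-degenerate on each of them. For
homomorphisms to $\Z^d$, Cantrell and Sharp \cite{cs} deduce this from the symmetry of $W_n$ and a density theorem of Gou\"ezel,
Math\'eus and Maucourant \cite{gmm}. Proposition \ref{delta} is a non-commutative version of their argument.\\
(ii) Once rotations are present, the Fourier transform no longer reduces the problem to finite matrices. We work in physical space
instead. A sharp upper bound makes the rescaled distributions precompact, and we then show that every limit is constant.\\
(iii) For Theorem \ref{meta} we have no automaton at our disposal. We use methods from the theory of self-avoiding walks, due to
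Kesten \cite{kes}, Madras \cite{mad} and Hammersley and Welsh \cite{hw}.\\

Finally, some hypothesis on $G$ is needed in both Theorem \ref{euclid} and Theorem \ref{lob}. For the first, let $F_2 \times \Z^2$,
with its standard generators, act on $\R$ through a dense embedding of $\Z^2$. A positive proportion of $W_n$ acts trivially,
so (\ref{ud}) fails. For the second, we have the following example.

\begin{proposition} \label{hecke}
There is a group of isometries of $\HH^2$ with a finite symmetric generating set whose spheres are uniformly distributed.
\end{proposition}

\begin{remark}
The group is $S$-arithmetic. Equidistribution for such groups, ordered by a norm, is well known (see \cite{coo} and \cite{gn}).
The point of Proposition \ref{hecke} is that this ordering can be reproduced by a word metric.
\end{remark}

\section{Preliminaries}
In Sections 2, 3 and 4, $G$ is a non-elementary hyperbolic group. We write $|g|$ for word length, $\partial G$ for the boundary and
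$(\cdot|\cdot)$ for the Gromov product at the identity. The letters $C$ and $c$ denote positive constants which may change from line to line.
We shall use the following known results.

\begin{proposition} \label{known}
\
\begin{enumerate}
\item \textup{(\cite{coor})} There is $\lambda>1$ with $\#W_n \asymp \lambda^n$. There is a quasi-invariant probability measure $\nu$ on $\partial G$,
ergodic for every finite index subgroup of $G$, such that $\nu\{\eta : (\xi|\eta) \ge n\} \asymp \lambda^{-n}$ uniformly in $\xi \in \partial G$ and $n \ge 0$.
\item \textup{(\cite{gmm})} If $\Lambda<G$ has infinite index then $\#(W_n \cap \Lambda)/\#W_n \to 0$.
\item \textup{(\cite{can}, \cite{gh})} There is a finite directed graph $\mathcal G$, with edges labelled by elements of $S$ and all vertices accessible from
an initial vertex $\ast$, such that multiplying labels gives a bijection from the paths of length $n$ starting at $\ast$ to $W_n$.
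\item \textup{(\cite{cf}, Lemma 4.10)} Call a strongly connected component of $\mathcal G$ maximal if its adjacency matrix has spectral radius $\lambda$.
The other components have smaller spectral radius, and no path meets two different maximal components.
\end{enumerate}
\end{proposition}

In (1), $\nu$ is the normalised Hausdorff measure of a visual metric. Ergodicity for a finite index subgroup is Coornaert's theorem applied to
its action on the Cayley graph of $G$.

We write $s_e$ for the label of an edge $e : u \to w$. A path $\gamma$ has length $l(\gamma)$, and $g_\gamma$ is the product of its labels.

\begin{definition}
Consider a Markov chain on a finite strongly connected directed graph labelled by $S$, with positive edge probabilities $P(e)$ and stationary
distribution $\pi$. Let $\PP_u$ be its law when started at $u$, let $u_n$ be its position at time $n$ and let $g_n$ be the product of the first $n$ labels.
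The chain is \emph{admissible} if $|g_\gamma|=l(\gamma)$ for all paths $\gamma$, and $\PP_u(g_n=g) \le C\lambda^{-n}$ for all $u$, $n$ and $g$.
\end{definition}

Let $r$ be a positive right eigenvector for a maximal component. Setting $P(e)=r(w)/(\lambda r(u))$ for $e:u \to w$ defines its \emph{Parry chain}.
This is admissible, because different paths from the same vertex represent different elements. The time reversal of an admissible chain, with
each label inverted, is also admissible, since a path and its reverse have comparable probabilities.

A path from $\ast$ which meets a maximal component consists of a path $\alpha$ ending at its first vertex $u$ in the component, a path inside the
component, and a path $\beta$ starting at its last vertex $w$ in the component. Hence, for $F : G \to \R$,
\begin{equation} \label{dec}
\lambda^{-n} \sum_{g \in W_n} F(g) = \sum_{l(\alpha)+l(\beta) \le n} c_{\alpha\beta}\, \E_u\big[F(g_\alpha g_m g_\beta) ;\, u_m=w\big]
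+ O\big(e^{-cn} \max_{W_n} |F|\big),
\end{equation}
where $m=n-l(\alpha)-l(\beta)$ and $c_{\alpha\beta}=\lambda^{-l(\alpha)-l(\beta)} r(u)/r(w)$. By Proposition \ref{known}(4), the sum of the $c_{\alpha\beta}$
with $l(\alpha)+l(\beta)=j$ is $O(e^{-cj})$.

Given a vertex $u$ of an admissible chain, let $\widetilde\Lambda_u<G \times \Z$ be the group generated by the pairs $(g_\gamma,l(\gamma))$, where $\gamma$ is a loop at $u$.
Let $\Lambda_u$ be its projection to $G$ and set
\[
\Delta_u=\{g \in G : (g,0) \in \widetilde\Lambda_u\}.
\]
Since $\PP_u(u_n=u) \le C\lambda^{-n} \#(W_n \cap \Lambda_u)$ and the left side does not tend to zero, Proposition \ref{known}(2) shows that $\Lambda_u$ has finite index in $G$.

Now let $G$ act by linear isometries on a Hilbert space. For a family $h=(h^u)$ of vectors indexed by the vertices, put
\[
\|h\|^2=\sum_u \pi(u)\|h^u\|^2, \qquad (Th)^u=\sum_{e : u \to w} P(e)\, s_e h^w .
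\]
Expanding the squares and using stationarity gives
\begin{equation} \label{var}
\|h\|^2-\|Th\|^2=\sum_u \sum_{e:u \to w} \pi(u)P(e) \|s_e h^w-(Th)^u\|^2 .
\end{equation}
Thus $T$ is a contraction, and $Th=h$ implies that $s_eh^w=h^u$ for every edge $e:u\to w$. In that case $h^u$ is fixed by $\Lambda_u$. In finite dimensions,
every family is the sum of an element of $\ker(1-T)$ and an element of the range of $1-T$.

For an isometric action of $G$ on a Euclidean space we write $gy=\theta(g)y+v(g)$, with $\theta(g)$ orthogonal. In the next proof, the use of $\nu$ to compare
different components follows Calegari and Fujiwara \cite{cf}.

\begin{proposition} \label{mart}
Let $G$ act isometrically on $\R^d$. There is a positive semi-definite matrix $\Sigma$, commuting with $\theta(G)$, with the following property. For each admissible
chain there are points $a^u \in \R^d$ and a bounded adapted sequence of symmetric matrices $A_n$ such that $M_n=g_n a^{u_n}$ is a martingale, its increments
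$D_n=M_{n+1}-M_n$ are bounded, and
\begin{equation} \label{cov}
\E_u\big[D_nD_n^{\top}+A_{n+1}-A_n \mid \mathcal F_n\big]=\Sigma .
\end{equation}
Here $\mathcal F_n$ is generated by the first $n$ steps. If there is a dense orbit, then $\Sigma$ is positive definite.
\end{proposition}

\begin{proof}
Take $T$ for the linear action $\theta$ and write
\[
\sum_{e:u \to w} P(e)v(s_e)=b^u+a^u-(Ta)^u, \qquad Tb=b .
\]
Then the mean of the points $s_ea^w$ is $a^u+b^u$, and $\theta(g_n)b^{u_n}=b^u$ under $\PP_u$. So $g_na^{u_n}-nb^u$ is a martingale with bounded increments, and
$v(g_n)/n \to b^u$ almost surely.

For $y \in \R^d$, let $E_y$ be the set of endpoints of geodesic rays $(\xi_n)$ with $v(\xi_n)/n \to y$. As $|v(g)-v(g')| \le C|g^{-1}g'|$, this condition depends only on
the endpoint. The sets $E_y$ are therefore disjoint, and $gE_y=E_{\theta(g)y}$. Now $(g_n)$ is a geodesic ray. If its endpoint $\eta$ has $(\xi|\eta) \ge n$, then $g_n$ lies within bounded
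distance of a point determined by $\xi$ and $n$, and this has probability $O(\lambda^{-n})$. By Proposition \ref{known}(1) and the Vitali covering lemma, the law of $\eta$ is absolutely
continuous with respect to $\nu$. Hence $\nu(E_{b^u})>0$. This set is $\Lambda_u$-invariant, so it has full measure, as do its translates. It follows that $b^u=b$ is independent of the
vertex and of the chain, and is fixed by $\theta(G)$.

In particular $g \mapsto \langle b,v(g)\rangle$ is a homomorphism, so its sum over $W_n=W_n^{-1}$ vanishes. Apply (\ref{dec}) to $F(g)=\langle b,v(g)\rangle/n-|b|^2$. The right side tends to zero,
so $b=0$ and $M_n$ is a martingale.

Let $Q^u=\E_u[D_0D_0^\top]$. Now take $T$ for the conjugation action on symmetric matrices, and write $Q^u=\Sigma^u+A^u-(TA)^u$, where $(\Sigma^u)$ is fixed by $T$.
With $A_n=\theta(g_n)A^{u_n}\theta(g_n)^{\top}$, we obtain (\ref{cov}) with $\Sigma^u$ on the right. Summing, the conditional covariances of $D_0,\ldots,D_{n-1}$ add up to $n\Sigma^u$, plus a martingale with
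bounded increments, plus $O(1)$. This is $n\Sigma^u+o(n)$ almost surely. The law of the iterated logarithm for martingales with bounded increments \cite{fre} now gives, almost surely,
\[
\limsup_{n\to\infty} \frac{\langle y,v(g_n)\rangle}{\sqrt{2n\log\log n}}=\langle y,\Sigma^u y\rangle^{1/2}
\]
for all rational $y$, and hence for all $y$. The left side depends only on the endpoint of the ray. The argument used for $b^u$ shows that $\Sigma^u=\Sigma$ is independent of the vertex and of the chain, and commutes with $\theta(G)$.

Let $\Pi$ be the orthogonal projection onto $\ker \Sigma$. It commutes with $\theta(G)$, so $\sum_u \pi(u)\tr(\Pi Q^u)=\tr(\Pi\Sigma)=0$. Thus $\Pi(s_ea^w-a^u)=0$ for every edge $e:u\to w$, and $\Lambda_u$ fixes the image of $a^u$ in
$\R^d/(\ker\Sigma)^\perp$. So $G$ has a finite orbit in this quotient. If one orbit in $\R^d$ is dense then all are, and the quotient must be a point.
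\end{proof}

The next result is the non-degeneracy statement on which Theorems \ref{euclid} and \ref{lob} rest.

\begin{proposition} \label{delta}
For every vertex $u$ of an admissible chain, $\Delta_u$ has finite index in $G$.
\end{proposition}

\begin{proof}
If $(1,p) \in \widetilde\Lambda_u$ for some $p \ne 0$, then $g \in \Delta_u$ whenever $(g,l) \in \widetilde\Lambda_u$ and $p$ divides $l$. So $\Delta_u$ has finite index in $\Lambda_u$, as required.
Otherwise $\widetilde\Lambda_u$ is the graph of a homomorphism $\ell:\Lambda_u \to \Z$. Consider the functions $f:G \to \R$ with $f(gh)=f(g)-\ell(h)$ for all $g \in G$ and $h \in \Lambda_u$. They form an affine space over the
finite dimensional space $\ell^2(G/\Lambda_u)$, on which $G$ acts isometrically by left translation. For $h \in \Lambda_u$ we have $(hf)(1)=f(1)+\ell(h)$. Hence $\|g_nf-f\| \ge n$ whenever $u_n=u$, which happens infinitely often.
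But $\|g_nf-f\|=o(n)$ almost surely, by Proposition \ref{mart}.
\end{proof}

\begin{lemma} \label{energy}
For each $g \in \Delta_u$ there are $C$ and $L$ such that, for every family $h$ and every $m \ge L$, the iterates $h_m=T^mh$ satisfy
\[
\|gh_m^u-h_m^u\|^2 \le C\big(\|h_{m-L}\|^2-\|h_{m+L}\|^2\big).
\]
\end{lemma}

\begin{proof}
Consider the pairs $(g,l) \in G \times \Z$ for which $\|gh_m^u-h_{m+l}^u\|^2$ has a bound of this form, with some $L \ge |l|$. By the triangle inequality and the monotonicity of $\|h_m\|$, they form a group. By (\ref{var}),
$\|s_eh_m^{w}-h_{m+1}^{w'}\|^2 \le C(\|h_m\|^2-\|h_{m+1}\|^2)$ for every edge $e:w' \to w$. So this group contains $(g_\gamma,l(\gamma))$ for each loop $\gamma$ at $u$, and hence contains $\widetilde\Lambda_u$.
\end{proof}

\section{Proof of Theorem \ref{euclid}}
Suppose that $G$ acts on $\R^d$ with a dense orbit. After conjugating by $\Sigma^{-1/2}$, which keeps the action isometric, we may assume that $\Sigma=I$. We shall prove the theorem with $c_0=(2\pi)^{-d/2}$.
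Let $p_t(y)=(2\pi t)^{-d/2}e^{-|y|^2/2t}$. We begin with an estimate at a large fixed scale. It comes from Lindeberg's method, with the error bounded in terms of the quantity being estimated (compare \cite{bol}).

\begin{lemma} \label{heat}
For each admissible chain there are $t_0$ and $C$ such that, for all $t \ge t_0$, $n \ge 0$, $y \in \R^d$ and all vertices $u$,
\[
|\E_u\, p_t(M_n-y)-p_{t+n}(M_0-y)| \le Ct^{-1/2}(t+n)^{-d/2}.
\]
\end{lemma}

\begin{proof}
Let $t \ge 2$ and $N=t+n$. For $0 \le k \le n$ put
\[
Y_k=p_{N-k}(M_k-y)+\tfrac12 \tr\big(A_k\nabla^2p_{N-k}(M_k-y)\big).
\]
For $\tau \ge 2$, $\tau' \in [\tau-1,\tau]$, $j \le 4$ and bounded $z'$, we have $|\nabla^jp_{\tau'}(z+z')| \le C\tau^{-j/2}p_{2\tau}(z)$. Also $\partial_\tau p_\tau=\frac12\tr\nabla^2p_\tau$. So, with $\tau=N-k$ and all functions evaluated at $M_k-y$, Taylor's formula gives
\[
Y_{k+1}-Y_k=\langle \nabla p_\tau,D_k\rangle+\tfrac12\tr\big((D_kD_k^\top+A_{k+1}-A_k-I)\nabla^2p_\tau\big)+O(\tau^{-3/2}p_{2\tau}).
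\]
The first two terms have mean zero, by Proposition \ref{mart}. Define
\[
Q=\max_{0 \le k \le n}\, \sup_y\, \E_u\, p_{N-k}(M_k-y)<\infty .
\]
Since $p_{2\tau}=p_\tau * p_\tau$, we have $\E_u\,p_{2(N-k)}(M_k-y) \le Q$. Summing the increments, we obtain
\[
|\E_u\,p_{N-k}(M_k-y)-p_N(M_0-y)| \le C_1t^{-1/2}Q \qquad (0 \le k \le n),
\]
where $C_1$ depends only on the chain. Thus $Q \le p_N(0)+C_1t^{-1/2}Q$. For $t \ge 4C_1^2$ this gives $Q \le 2p_N(0)$, and the lemma follows.
\end{proof}

Take $t=t_0$, note that $M_n-v(g_n)$ is bounded, and apply the lemma to a chain and to its reversal. We find that, for all $y \in \R^d$, $R \ge 1$ and $n \ge 1$,
\begin{equation} \label{upper}
\PP_u(|v(g_n)-y| \le R)+\PP_u(|v(g_n^{-1})-y| \le R) \le CR^dn^{-d/2}.
\end{equation}

To pass to small scales we would like to use translations, but the image of $G$ need not contain any. The next lemma provides a substitute. Its last step is the Solovay--Kitaev argument, in the form for perfect groups
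found in \cite{kup}. Varj\'u \cite{varju} uses related estimates on compact groups for the same purpose.

\begin{lemma} \label{near}
Let $\Gamma$ be a group of isometries of $\R^d$ whose closure $H$ is connected and transitive. Let $V$ be the orthogonal complement of the space of vectors fixed by $\theta(H)$. For each $z$ in a dense subset of $V$, there are a finite set $F \subset \Gamma$ and $C>0$
such that, for every $n \ge 3$, some product $g$ of at most $C(\log n)^C$ elements of $F$ satisfies
\[
\|\theta(g)-I\|+|v(g)-z| \le n^{-d-2}.
\]
\end{lemma}

\begin{proof}
Identify vectors with translations, and let $V_0$ be the identity component of the translation subgroup of $H$. The Lie algebra of $H/V_0$ embeds in $\mathfrak{so}(d)$, so it is the sum of its centre and a compact semisimple algebra. Therefore a Levi subgroup $K$ of $H$ is compact, and
$V_0K$ is normal in $H$ with abelian quotient. The fixed set of $V_0K$ in $\R^d/V_0$ is non-empty and $H$-invariant, so it is everything. Thus $H$ acts on $\R^d/V_0$ as a transitive abelian group. The elements of such a group have constant displacement, so they are translations.
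The vectors $(\theta(h)-I)y$, with $h \in H$ and $y \in V$, span $V$, and we conclude that $V \subset V_0$.

These vectors are commutators in $H$, and $K=[K,K]$. On the other hand $H'=[H,H]$ lies in $V_0K$ and acts trivially on $\R^d/V$. Hence $H'=V \rtimes K$. In the same way $H''=V_1 \rtimes K$, where $V_1$ is the orthogonal complement of the vectors fixed by $\theta(K)$.
So $H''$ is a closed connected group with perfect Lie algebra. The groups $\Gamma'$ and $\Gamma''$ are dense in $H'$ and $H''$. In particular, the $z \in V$ such that $zk \in \Gamma'$ for some $k \in K$ are dense in $V$. It remains to approximate $k^{-1} \in H''$ by short words in a finite subset of $\Gamma''$.

Give $H''$ a left invariant Riemannian metric, let $\Omega$ be a ball about the identity containing $k^{-1}$, and choose a basis of the Lie algebra of the form $[X_i,Y_i]$, $1 \le i \le q$. For small $\epsilon$, any element within $\epsilon$ of the identity is within $O(\epsilon^{3/2})$ of a product
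$\prod_i[\exp(s_iX_i),\exp(t_iY_i)]$ with $s_i,t_i=O(\epsilon^{1/2})$. The commutator map has zero derivative at $(1,1)$, so moving each of the $2q$ entries by $\epsilon$ moves the product by $O(\epsilon^{3/2})$. Consequently, if every point of $\Omega$ is within $\epsilon$ of a word of length at most $l$,
then every point of $\Omega$ is within $\epsilon^{4/3}$ of a word of length at most $(4q+1)l$. Start with a sufficiently fine finite symmetric net in $\Gamma''$ and iterate.
\end{proof}

Now fix a Parry chain, a vertex $w$, a point $x \in \R^d$ and a radial function $\psi \in C_c^\infty(\R^d)$ with $\psi \ge 0$ and $\int\psi=1$. Define
\[
h_n^u(y)=\E_u[\psi(y-g_nx);\, u_n=w].
\]
Let $G$ act on functions by $(gf)(y)=f(g^{-1}y)$. Since $\psi$ is radial, $h_{n+1}=Th_n$. The function $h_n^u$ has integral at most one and is supported in a ball of radius $O(n)$ about the origin. By (\ref{upper}),
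\begin{equation} \label{bounds}
\|h_n^u\|_\infty+\|\nabla h_n^u\|_\infty+\|h_n^u\|_2^2 \le Cn^{-d/2}.
\end{equation}

The closure of the image of $G$ acts properly with a dense orbit, so it is transitive. Its identity component $H$ is then also transitive, and has finite index because stabilisers are compact. By Proposition \ref{delta}, we can choose a finite index normal subgroup $G_0$ of $G$ which maps into $H$ and lies in every $\Delta_u$.
Its image is dense in $H$. Let $V$ be as in Lemma \ref{near}. Then $V$ is $\theta(G)$-invariant, and $G_0$ acts on $\R^d/V$ by a dense group of translations.

\begin{lemma} \label{vinv}
For all $y \in \R^d$ and $z \in V$ we have $h_n^u(y+z)-h_n^u(y)=o(n^{-d/2})$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$. Choose a finite set $Z$ of vectors given by Lemma \ref{near} which is $\epsilon$-dense in the ball of radius $|z|$ in $V$. Let $F \subset G_0$ be a finite set which serves for all of them, and let $L$ serve in Lemma \ref{energy} for all elements of $F$ and all vertices.
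By (\ref{bounds}) and telescoping, for large $n$ there is $m \in [n/3,2n/3]$ with
\[
\|h_{m-L}\|^2-\|h_{m+L}\|^2=O(n^{-d/2-1}).
\]
Let $z' \in Z$ and let $g$ be the approximating product. Lemma \ref{energy} and the triangle inequality give $\|gh_m^{u'}-h_m^{u'}\|_2^2=O((\log n)^{C}n^{-d/2-1})$ for every vertex $u'$. By (\ref{bounds}) and the size of the support, $gh_m^{u'}$ differs from $h_m^{u'}(\cdot-z')$ by $O(n^{-d-1})$ in $L^2$. Therefore
\[
\omega(y')=\max_{u'}\max_{z' \in Z}|h_m^{u'}(y'+z')-h_m^{u'}(y')|
\]
satisfies $\|\omega\|_2^2=o(n^{-d/2})$. It also has Lipschitz constant $O(n^{-d/2})$. It follows that only $o(n^{d/2})$ unit lattice cubes contain a point where $\omega>\epsilon n^{-d/2}$. By (\ref{upper}), the probability that $g_{n-m}^{-1}y$ lies in one of them tends to zero.

Now $h_n^u(y)=\E_u\,h_m^{u_{n-m}}(g_{n-m}^{-1}y)$. Replacing $y$ by $y+z$ moves the argument by $\theta(g_{n-m})^{-1}z$, which is within $\epsilon$ of $Z$. Hence
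\[
n^{d/2}|h_n^u(y+z)-h_n^u(y)| \le C\epsilon+n^{d/2}\,\E_u\,\omega(g_{n-m}^{-1}y) \le (C+1)\epsilon+o(1),
\]
with $C$ independent of $\epsilon$.
\end{proof}

By (\ref{bounds}), any sequence of integers tending to infinity has a subsequence $n_i$ along which $n_i^{d/2}h^u_{n_i+k}$ converges locally uniformly for all $u$ and all $k \in \Z$. Call the limits $\phi_k^u$. They are uniformly bounded and satisfy $\phi_{k+1}=T\phi_k$.
By Lemma \ref{vinv}, we may regard them as functions on $\R^d/V$. We deal with the remaining directions by an argument of Choquet--Deny type.

\begin{lemma} \label{const}
Each function $\phi_k^u$ is constant.
\end{lemma}

\begin{proof}
For $g \in G_0$, let $\bar v(g)$ be its translation vector on $\R^d/V$. We first claim that, at every vertex $u$, there are loops $\alpha$ and $\beta$ of equal length, with $g_\alpha,g_\beta \in G_0$ and $\bar v(g)=\bar v(g_\alpha)-\bar v(g_\beta)$.
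Let $\mathcal M \subset \widetilde\Lambda_u$ be the monoid coming from loops at $u$. Its image in the finite group $G/G_0$ is a group, so $\mathcal M$ contains coset representatives for $\widetilde\Lambda_u \cap (G_0 \times \Z)$. By Schreier's lemma, this subgroup is generated by elements $pq^{-1}$, where $p,q \in \mathcal M$ have the same image.
If $j=[G:G_0]$ then $pq^{-1}=(pq^{j-1})(q^j)^{-1}$, so the subgroup is generated by $\mathcal M \cap (G_0 \times \Z)$. It contains $(g,0)$. The claim follows by applying the homomorphism $(g',l) \mapsto (\bar v(g'),l)$, whose target is abelian.

Fix $z \in \bar v(G_0)$. Its orbit $Z$ under the linear action of $G$ is a finite subset of $\bar v(G_0)$. Put $\delta_k^u(y,z')=\phi_k^u(y+z')-\phi_k^u(y)$ and let $\sigma$ be the supremum of this over all $k$, $u$, $y$ and $z' \in Z$. For each $l$,
\[
\delta_k^u(y,z')=\E_u\,\delta_{k-l}^{u_l}\big(g_l^{-1}y,\theta(g_l)^{-1}z'\big).
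\]
Choose $k,u,y,z'$ for which the left side exceeds $\sigma-\epsilon$. Then the term on the right corresponding to a path of probability $p$ exceeds $\sigma-\epsilon/p$. Take loops $\alpha,\beta$ at $u$ for the vector $z'$, and consider the paths $\alpha^j\beta^{N-j}$, $1 \le j \le N$.
They have a common length $l$, and the corresponding terms are $\delta_{k-l}^u(y-N\bar v(g_\beta)-jz',z')$. Their sum telescopes, so
\[
N\sigma-C_N\epsilon \le 2\sup_{k,u}\|\phi_k^u\|_\infty ,
\]
where $C_N$ does not depend on $\epsilon$, as there are finitely many pairs $(u,z')$. Letting $\epsilon \to 0$ and then $N \to \infty$ gives $\sigma \le 0$. The same holds for $-z$. So the continuous functions $\phi_k^u$ are invariant under the dense group $\bar v(G_0)$.
\end{proof}

\begin{lemma} \label{llt}
For every $y \in \R^d$, we have $n^{d/2}h_n^u(y)-c_0\PP_u(u_n=w) \to 0$.
\end{lemma}

\begin{proof}
Pass to a subsequence as above along which, in addition, $\PP_u(u_n=w)$ converges to some $\kappa$. We must show that the constant $\phi_0^u$ equals $c_0\kappa$. By dominated convergence, for any $t>0$,
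\[
\phi_0^u=\int p_t\,\phi_0^u=\lim_{n=n_i \to\infty} n^{d/2}\,\E_u[(p_t*\psi)(g_nx);\,u_n=w].
\]
Fix $j \ge 1$. As $g_nx-M_{n-j}$ is bounded in terms of $j$, for $t \ge 1$ we have
\[
|(p_t*\psi)(g_nx)-p_t(M_{n-j})| \le C_jt^{-1/2}p_{2t}(M_{n-j}).
\]
The possible values of $u_{n-j}$ lie in a single cyclic class of the chain. So $\PP_u(u_n=w \mid \mathcal F_{n-j})$ differs from $\PP_u(u_n=w)$ by at most $\epsilon_j$, where $\epsilon_j \to 0$ as $j \to \infty$. Lemma \ref{heat} now gives
$|\phi_0^u-c_0\kappa| \le C\epsilon_j+C_j't^{-1/2}$ for $t \ge t_0$. Let $t \to \infty$ and then $j \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
Fix $x,y \in \R^d$ and apply (\ref{dec}) to $F(g)=n^{d/2}\psi(y-gx)-c_0$. Since
\[
\psi(y-g_\alpha g_mg_\beta x)=\psi(g_\alpha^{-1}y-g_m(g_\beta x)),
\]
each expectation tends to zero by Lemma \ref{llt}. With $j=l(\alpha)+l(\beta)$, it is also $O((1+j)^d)$ uniformly in $n$. This follows from (\ref{upper}) if $j \le n/2$ and is trivial otherwise. By dominated convergence, the measures
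\[
\mu_n=\frac{n^{d/2}}{\#W_n}\sum_{g \in W_n}\delta_{gx}
\]
satisfy $(\mu_n*\psi)(y) \to c_0$ for all $y$ and all $\psi$ as above. They are therefore uniformly bounded on compact sets, and every vague limit $\mu$ has $\mu*\psi=c_0$. Letting $\psi$ run through an approximate identity shows that $\mu$ is $c_0$ times Lebesgue measure.
\end{proof}

\section{Proof of Theorem \ref{lob}}
Suppose that the balls are uniformly distributed. Then $Gx$ is dense, so the closure $H$ of the image of $G$ is transitive. Thus $X=H/K$, where $K$ is the compact stabiliser of $x$, and volume lifts to a left Haar measure.
Choose a closed ball $U$ about $x$, of radius $\rho>0$ and with null boundary. Put
\[
\mathcal R=\{g \in G: gx \in U\}, \qquad N_n=\#(B_n \cap \mathcal R), \qquad \lambda_0=\limsup_{n\to\infty}N_n^{1/n}.
\]

\begin{lemma} \label{low}
We have $\lambda_0>1$.
\end{lemma}

\begin{proof}
The set $\mathcal R$ is symmetric and infinite. It generates $G$, because $x$ can be joined to any $gx$ by a chain of orbit points with steps shorter than $\rho$. The closed ball of radius $2\rho$ about $x$ is covered by $FU$ for some finite $F \subset G$.
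So $\mathcal R^2 \subset F\mathcal R$ and, by induction, $\mathcal R^j \subset F^{j-1}\mathcal R$. Arzhantseva and Lysenok \cite{al} proved that there is $c>0$ such that the growth rate of $G$ with respect to any finite generating set $A$ is at least $c\,\#A$.
We can therefore find a finite symmetric generating set $A \subset \mathcal R$, containing $1$, with $\#A^j \ge (2\#F)^j$ for all $j$. Since $A^j \subset F^{j-1}(\mathcal R \cap B_{Cj})$ for some integer $C$, we get $N_{Cj} \ge 2^j$.
\end{proof}

\begin{lemma} \label{high}
If $H$ is not amenable then $\lambda_0<\lambda$.
\end{lemma}

\begin{proof}
Fix a Parry chain. We first check, as in \cite{dg}, that no $\Delta_u$ has almost invariant unit vectors in $L^2(X)$. The squares of such vectors, lifted to $H$, would accumulate on a $\Delta_u$-invariant mean. On the bounded functions whose left translates vary continuously in the supremum norm,
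this mean would be invariant under the closure of $\Delta_u$. That closure has finite index in $H$ by Proposition \ref{delta}, so averaging over cosets would show that $H$ is amenable.

Hence there are finite sets $F_u \subset \Delta_u$ with $\|f\|^2 \le C\sum_{g \in F_u}\|gf-f\|^2$ for all $f \in L^2(X)$. Lemma \ref{energy}, with $m=L$ large enough, gives
\[
\|T^{2L}h\|^2 \le \|T^Lh\|^2 \le C(\|h\|^2-\|T^{2L}h\|^2).
\]
So $\|T^m\|=O(e^{-cm})$. Given $y,y' \in X$, let every $h^w$ be the indicator function of the ball of radius $\rho$ about $y$, and pair $(T^mh)^u$ with the indicator function of the ball of radius $2\rho$ about $y'$.
As $X$ is homogeneous, we obtain $\PP_u(d(g_my,y') \le \rho)=O(e^{-cm})$ uniformly in $y$ and $y'$. Now apply (\ref{dec}) to the indicator function of $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lob}]
Let $f \in C_c(H)$ be non-negative, non-zero and bi-invariant under $K$. Both $f(h)$ and $f(h^{-1})$ define functions on $X$, and they have the same sum over $B_n=B_n^{-1}$. By uniform distribution they have the same integral.
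The modular function is continuous and bi-invariant under $K$, so it is trivial.

Suppose that $H$ is not amenable. By Lemmas \ref{low} and \ref{high}, we may choose $1<t_1<\lambda_0<t_2<\lambda$. For each $a \in G$, uniform distribution applied to $a^{-1}U$ and $U$ gives
\[
\#\{g \in \mathcal R:|a^{-1}g| \le n\} = (1+o(1))N_n .
\]
We sum this over $a \in W_m$. If $|g|=n+i$ and $|a^{-1}g| \le n$, then $i \le m$ and $(a|g) \ge (m+i)/2$. When $i \ge -m$, hyperbolicity then puts $a$ within $(m-i)/2+C$ of a point which depends only on $g$, $m$ and $i$. So $g$ is counted at most $C\lambda^{(m-i)/2}$ times.
Elements with $|g| \le n-m$ are counted at most $C\lambda^m$ times. Therefore, for some $n_0=n_0(m)>m$,
\begin{equation} \label{sub}
N_n \le C_2\sum_{i=-m}^m \lambda^{-(m+i)/2}N_{n+i} \qquad (n \ge n_0),
\end{equation}
where $C_2$ does not depend on $m$. Fix $m$ so large that, for $t=t_1$ and $t=t_2$,
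\[
C_2\sum_{i=-m}^m\lambda^{-(m+i)/2}t^i \le C_2(2m+1)\max\{t^{-m},(t/\lambda)^m\}<1 .
\]
Let $\epsilon>0$. The ratio $N_n/(N_{n_0}t_1^n+\epsilon t_2^n)$ tends to zero, so it attains a positive maximum. By (\ref{sub}), it cannot do so at any $n \ge n_0$, so the maximum is at most one. Letting $\epsilon \to 0$ gives $N_n \le N_{n_0}t_1^n$ for all $n$,
which contradicts $t_1<\lambda_0$. Hence $H$ is amenable.

Finally, suppose that $X=\HH^d$ and let $\Omega=\{h \in H:d(hx,x) \le 1\}$. In an amenable unimodular group there is a compact set $E$ such that $E\Omega$ has less than twice the Haar measure of $E$ \cite{eg}.
Then the closed $1$-neighbourhood of $Ex$ has less than twice the volume of $Ex$. This is impossible, since moving each point a unit distance away from a fixed point at infinity multiplies volume by $e^{d-1}>2$.
\end{proof}

\section{Proof of Theorem \ref{meta}}
In this section $G$ is the free metabelian group on $a_1,\ldots,a_k$, and $\lambda$ is its growth rate, so that $\lambda^n \le \#B_n \le \lambda^{n+o(n)}$. A word in the generators traces a path from $0$ in the grid $\Z^k$, with $a_i$ corresponding to the step $e_i$.
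The net number of times that it crosses each oriented edge defines an integral $1$-chain. Two words represent the same element $g \in G$ if and only if they give the same chain $c_g$ \cite{mruv}. In particular, distinct positive words represent distinct elements, so $\lambda \ge 2$.

Identify the plane with $\mathbb C$, with $x=0$, and write $gz=\theta(g)z+v(g)$ as before. For $q \in \Z^k$ put $\theta^q=\prod_i\theta(a_i)^{q_i}$. Induction on word length gives
\begin{equation} \label{flow}
v(g)=\sum_{i=1}^k\sum_{q \in \Z^k}c_g(q,q+e_i)\,\theta^q\,v(a_i).
\end{equation}
Since the image is dense, some generator acts as a rotation of infinite order and some other generator moves its centre. So we may assume that $\zeta=\theta(a_1)$ is not a root of unity and that $a_1a_2a_1^{-1}a_2^{-1}$ acts as translation by $\tau \ne 0$.
Thus the oriented boundary of the unit square at $q$ spanned by $e_1$ and $e_2$ contributes $\theta^q\tau$ to (\ref{flow}).

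The following observation is also a consequence of the length formula in \cite{mruv}.

\begin{lemma} \label{flip}
If an integral chain $c'$ has the same boundary as $c_g$, and $|c'(e)|=|c_g(e)|$ for every edge $e$, then $c'=c_{g'}$ for an element $g'$ with $|g'|=|g|$.
\end{lemma}

\begin{proof}
Suppose that a shortest path for $g$ crosses $e$ a total of $m(e)$ times. Then $m(e) \ge |c'(e)|$ and $m(e) \equiv c'(e) \pmod 2$. Take $m(e)$ copies of each edge $e$ and orient $(m(e)+c'(e))/2$ of them forwards. The resulting directed graph is connected, and at each vertex the
difference between out-degree and in-degree is the same as for the original path. So it has an Euler trail from $0$, and $|g'| \le |g|$. The reverse inequality follows by symmetry.
\end{proof}

Let $r \ge 1$. Partition $\Z^k$ into the \emph{boxes} $q+\{0,\ldots,3r\}^k$, with $q \in (3r+1)\Z^k$. In each box we mark the $r$ unit squares spanned by $e_1$ and $e_2$ at the points $q+(3j-2)e_1+e_2$, $1 \le j \le r$. Call a box \emph{active} for $g$ if, on the edges of each of its
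marked squares, $c_g$ agrees with plus or minus the oriented boundary of that square. We need a pattern theorem, which we prove by the double counting method of \cite{kes} and \cite{mad}.

\begin{lemma} \label{pattern}
For each $r$ there are $\alpha,c>0$ such that only $O(e^{-cn}\lambda^n)$ elements of $B_n$ have fewer than $\alpha n$ active boxes.
\end{lemma}

\begin{proof}
Choose a shortest path for each $g \in B_n$, and let $\beta>0$. There are at most $C^{\beta n}$ connected sets of at most $\beta n$ boxes containing the origin. Each supports at most $2^{M}\binom{n+M}{M}$ chains of $\ell^1$ norm at most $n$, where $M=\lceil C\beta n\rceil$.
So, if $\beta$ is small, only $O((3/2)^n)$ elements have paths visiting at most $\beta n$ boxes. We discard these.

For each remaining $g$, at least $\beta n/2$ of the visited boxes are \emph{light}, meaning that $c_g$ has $\ell^1$ norm at most $2/\beta$ on the edges inside the box. Each edge of a marked square lies on another unit square in the same box which has no other marked edge.
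So a light box can be made active by adding a cycle which is supported in the box and belongs, up to translation, to a fixed finite list $\mathcal Z$. Since the box is visited, this can be done by splicing a closed path of bounded length into the path of $g$. It does not affect other boxes.

Let $j=\lceil\alpha n\rceil$, and let $\mathcal B$ be the set of remaining elements with fewer than $j$ active boxes. From each $g \in \mathcal B$ and each set of $j$ light visited boxes we obtain an element of $B_{n+Cj}$ with fewer than $2j$ active boxes. Such an element arises in at most $4^j(\#\mathcal Z)^j$ ways. Hence
\[
\#\mathcal B\,\Big(\frac{\beta n}{2j}\Big)^j \le (4\#\mathcal Z)^j(2k+1)^{Cj}\#B_n .
\]
For small $\alpha$ and large $n$, this gives $\#\mathcal B \le 2^{-j}\#B_n$.
\end{proof}

\begin{lemma} \label{slow}
For every $\eta>0$, at least $\lambda^{n-o(n)}$ elements $g \in W_n$ satisfy $|v(g)| \le \eta n$.
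\end{lemma}

\begin{proof}
Call the first coordinate the height, and call a path a \emph{bridge} if its height is minimal at its start and maximal at its end. We unfold paths as in \cite{hw}. Cut a path of length at most $m$ at a time of minimal height. Cut the later part at the last time of maximal height,
then cut what remains at the last time of minimal height, and so on. Treat the earlier part in the same way, with time reversed. In each part, the height differences of the pieces strictly decrease from the second piece onwards, so there are $O(\sqrt m)$ pieces.
Each piece is a bridge, or becomes one on replacing $a_1$ by $a_1^{-1}$. Concatenating these bridges, with a step $a_1$ between consecutive ones, gives a bridge of length at most $m'=m+O(\sqrt m)$.

The pieces now occupy disjoint slabs. So the chain of the new bridge, together with the list of signed height differences, determines the chain of each piece and hence the original element. There are $e^{o(m)}$ such lists.
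By the pigeonhole principle, there is a set $\mathcal A$ of $\lambda^{m-o(m)}$ elements which are represented by bridges of length at most $m'$ with a common endpoint $q$, and whose values of $v$ lie in one unit square.

Choose $p \in \{1,2\}$ so that $\sigma=\theta^q\zeta^p$ satisfies $|\sigma-1| \ge |\zeta-1|/2$, and let $l=\lfloor n/(m'+2)\rfloor$. The products $h=h_1a_1^p\cdots h_la_1^p$, with $h_i \in \mathcal A$, lie in $B_n$. They are distinct, because the factors occupy disjoint slabs. Moreover
\[
v(h)=\sum_{i=1}^l\sigma^{i-1}v(h_ia_1^p)=O(m+l),
\]
with a constant independent of $m$, since the $v(h_ia_1^p)$ are within $O(1)$ of a single number of size $O(m)$.

Each $h$ is represented by a bridge, ending at height $b \ge 0$, say. The retraction of the grid which lowers all heights above $b$ to $b$ sends any path for $ha_1^j$ to a path for $h$, and collapses at least $j$ of its steps. So $|ha_1^j|=|h|+j$ for $j \ge 0$.
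As $a_1$ is a rotation, $v(ha_1^j)-v(h)$ is bounded. Thus $h \mapsto ha_1^{n-|h|}$ produces at least $(\#\mathcal A)^l/(n+1)$ elements of $W_n$ with $|v| \le C(m+n/m)$. Since $m$ can be taken arbitrarily large, the lemma follows.
\end{proof}

Reversing marked squares will give rise to random sums of the form
\begin{equation} \label{signs}
Z=z_0+\sum_{i=1}^N\sum_{j=1}^r\pm w_{ij}, \qquad w_{ij}=\omega_i\zeta^{3j}\tau, \quad |\omega_i|=1,
\end{equation}
where the signs are independent and fair.

\begin{lemma} \label{tilt}
Let $f_1,f_2 \in C_c(\mathbb C)$ be non-negative with integral one, and let $\epsilon>0$. There are $r$, $N_0$, $C$ and $\delta>0$ such that every sum (\ref{signs}) with $N \ge N_0$ and $|z_0| \le \delta N$ satisfies
\[
\E f_1(Z) \le (1+\epsilon)\,\E f_2(Z) \qquad\text{and}\qquad \E f_2(Z) \ge (CN)^{-1}e^{-C|z_0|^2/N}.
\]
\end{lemma}

\begin{proof}
We can choose continuous integrable real functions $F_1 \ge f_1$ and $F_2 \le f_2$, with integrals as close to one as we like, whose Fourier transforms are supported in some disc $|\xi| \le R$. (Convolve with a Schwartz approximate identity with compactly supported transform, then add or subtract a small multiple of a
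positive integrable function with compactly supported transform and polynomial decay.) Let $\kappa=\min\{|\tau|/2,1/(2R)\}$. The powers of $\zeta^3$ are dense in the circle. So, if $r$ is large, then for each $i$ and each $|\xi| \le R$ there is $j \le r$ with
\begin{equation} \label{arc}
\kappa|\xi| \le \langle\xi,w_{ij}\rangle \le 2\kappa|\xi| \le 1 .
\end{equation}
Consider
\[
\Phi(y)=\log\E e^{\langle y,Z\rangle}=\langle y,z_0\rangle+\sum_{i,j}\log\cosh\langle y,w_{ij}\rangle .
\]
By (\ref{arc}), its Hessian on the unit disc lies between $cNI$ and $CNI$. So, for small $\delta$, it has a minimum at a point $y$ with $|y| \le C|z_0|/N \le 1$, and $\Phi(y) \ge -C|z_0|^2/N$.

Let $\widetilde\E$ denote expectation after weighting by $e^{\langle y,Z\rangle-\Phi(y)}$. The signs remain independent, with probabilities bounded away from zero. The sum $Z$ now has mean zero and covariance $N\Sigma_N$, where $cI \le \Sigma_N \le CI$.
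By (\ref{arc}), its characteristic function satisfies $|\chi(\xi)| \le e^{-cN|\xi|^2}$ for $|\xi| \le R$. As the summands are bounded, $\chi(\xi/\sqrt N)-e^{-\langle\xi,\Sigma_N\xi\rangle/2} \to 0$ locally uniformly in $\xi$, and uniformly in $z_0$ and the $\omega_i$. Fourier inversion gives, with the same uniformity,
\[
N\,\widetilde\E F_s(Z)=\frac{1}{2\pi\sqrt{\det\Sigma_N}}\int F_s+o(1) \qquad (s=1,2).
\]
Finally, $\E f_s(Z)=e^{\Phi(y)}\widetilde\E[f_s(Z)e^{-\langle y,Z\rangle}]$, and $e^{-\langle y,Z\rangle}=1+O(\delta)$ on the support of $f_s$. Both inequalities follow on taking $\delta$ small and $N_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meta}]
Let $f_1$, $f_2$, $\epsilon$, $r$ and $\delta$ be as in Lemma \ref{tilt}, and let $\alpha$ be given by Lemma \ref{pattern}. Call two elements equivalent if their chains differ by reversing marked squares in active boxes. This operation preserves the set of active boxes and, by Lemma \ref{flip}, the word length.
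So $W_n$ is a union of classes. By (\ref{flow}), if $g$ is uniform in a class with $N$ active boxes, then $v(g)$ has the form (\ref{signs}). Here $N \le n$, so Hoeffding's inequality gives
\begin{equation} \label{hoeff}
\PP(|Z-z_0| \ge s) \le 4e^{-cs^2/n}.
\end{equation}

The classes with $N<\alpha n$ contain $O(e^{-cn}\lambda^n)$ elements. By (\ref{hoeff}), the classes with $N \ge \alpha n$ and $|z_0|>\delta N$ contain $O(e^{-cn}\lambda^n)$ elements with $v(g)$ in the support of $f_1$. For large $n$, Lemma \ref{tilt} applies to all other classes. Hence
\begin{equation} \label{compare}
\sum_{g \in W_n}f_1(v(g)) \le (1+\epsilon)\sum_{g \in W_n}f_2(v(g))+O(e^{-cn}\lambda^n).
\end{equation}

It remains to show that the error term is negligible. Let $0<\eta<\alpha\delta/2$ and consider the elements supplied by Lemma \ref{slow}. By Lemma \ref{pattern} and (\ref{hoeff}), only an exponentially small proportion of them lie in classes with $N<\alpha n$ or $|z_0|>2\eta n$.
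So the classes with $N \ge \alpha n$ and $|z_0| \le 2\eta n$ contain $\lambda^{n-o(n)}$ elements. The second inequality of Lemma \ref{tilt} gives
\[
\sum_{g \in W_n}f_2(v(g)) \ge e^{-4C\eta^2n/\alpha}\lambda^{n-o(n)}.
\]
For small $\eta$ this dominates the error in (\ref{compare}). So the upper limit of the ratio in (\ref{ud}) is at most $1+\epsilon$. Letting $\epsilon \to 0$ and exchanging $f_1$ and $f_2$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{hecke}}
Let $\mathcal O$ be a maximal order in a quaternion division algebra over $\mathbb Q$ which splits over $\R$ and over $\mathbb Q_p$. Let $G$ be the group of elements of norm one in $\mathcal O[1/p]$, modulo $\pm1$. It acts faithfully on $\HH^2$, and it acts on the Bruhat--Tits tree of $\mathrm{SL}_2(\mathbb Q_p)$.
Let $o$ be the vertex determined by $\mathcal O$. By strong approximation, $G$ is transitive on the vertices at even distance from $o$. The stabiliser $G_o$ is a cocompact Fuchsian group, so every point of $\HH^2$ is within some distance $D$ of $G_ox$. Let $\ell(g)$ be half the distance from $o$ to $go$, and define
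\[
S=\{g \ne 1:\ell(g) \le 1,\ d(x,gx) \le 2D+1\}.
\]
This set is symmetric, and it is finite because $\{g:\ell(g) \le 1\}$ is a finite union of cosets of $G_o$.

Suppose that $n \ge \max\{1,\ell(g),d(x,gx)\}$. Choose points $x=y_0,\ldots,y_n=gx$ with consecutive distances at most $1$, and vertices $o=o_0,\ldots,o_n=go$ with consecutive distances $0$ or $2$. We can find $h_i \in G$ with $h_io=o_i$ and $d(h_ix,y_i) \le D$, where $h_0=1$ and $h_n=g$.
Then $h_{i-1}^{-1}h_i \in S \cup \{1\}$. So $S$ generates $G$ and $|g| \le n$. We also have $|g| \ge \ell(g)$. It follows that, if $n \ge 2$ and $d(x,gx) \le n-1$, then $|g|=n$ if and only if $\ell(g)=n$.

Given $f \in C_c(\HH^2)$, put $\bar f(y)=\sum_{h \in G_o}f(hy)$. For all large $n$ we now have
\[
\sum_{g \in W_n}f(gx)=\sum_{g \in G_o\backslash\{\ell=n\}}\bar f(gx).
\]
The points on the right form a Hecke orbit in the compact quotient $G_o\backslash\HH^2$. As $n \to \infty$, the average of any continuous function over these orbits converges to its mean \cite{coo}. The mean of $\bar f$ is a fixed multiple of $\int f$, so (\ref{ud}) holds. \qed

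\end{document}
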